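# Minimal submanifolds of maximal functional dimension: the Harvey–Lawson geometries and a Hermitian symmetric series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimal $n$-dimensional submanifolds of Euclidean space depend on arbitrary functions of $n-1$ variables. So do the special Lagrangian, associative, coassociative and Cayley submanifolds of Harvey and Lawson. For $n\ge3$ we determine all geometries with this property. We consider analytic involutive systems of any order, in any codimension and with variable coefficients, whose solutions are minimal and depend on functions of $n-1$ variables.

Apart from reduction of the codimension and the four Harvey–Lawson geometries, there is exactly one further series. It consists of the minimal Lagrangian submanifolds of $\mathbb R\times\mathrm{Cone}(F)$, where $F$ is a standardly embedded compact Hermitian symmetric space of complex dimension $n-1$. These families are not defined by first-order equations or by a calibration. In particular, the Harvey–Lawson list is complete both among calibrated geometries and among Landsberg's involutive $m$-subsets of this functional dimension.

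## 1 Introduction

### 1.1 Formulation of the problem

Minimal submanifolds $M^n\subset\mathbb R^{n+m}$ depend locally on $2m$ functions of $n-1$ variables. For $n\ge3$ no Weierstrass representation is available, and it is natural to look for special families defined by additional differential equations. Most such constraints leave far fewer solutions. Harvey and Lawson [13] found four which still leave functions of $n-1$ variables.

*Table 1: The Harvey–Lawson geometries*

| Geometry | Dimension | Ambient space | Group $G$ | Functions of $n-1$ variables |
|---|---|---|---|---|
| special Lagrangian | $n$ | $\mathbb C^n$ | $SU(n)$ | 2 |
| coassociative | 4 | $\mathbb R^7$ | $G_2$ | 2 |
| associative | 3 | $\mathbb R^7$ | $G_2$ | 4 |
| Cayley | 4 | $\mathbb R^8$ | $Spin(7)$ | 4 |

Each is defined by requiring the tangent planes to lie in the face of a constant calibration. We address two questions.

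- Are there other first-order systems, calibrated or not, that imply minimality and have this many solutions?
- Do new geometries appear if one allows equations of higher order, or with variable coefficients?

Calibrations have been classified in low dimensions, see [7, 14] and, for partial results in $\mathbb R^8$, [8]. The closest work to ours is that of Landsberg [16, 17]. He called a submanifold $X$ of the Grassmannian an *$m$-subset* if every submanifold with Gauss image in $X$ is minimal. He constructed $m$-subsets that are not faces, and proved dimension bounds and rigidity theorems.

Robles [19] studied the systems defined by critical planes of calibrations. Ball and Madnick [1] determined the $G_2$- and $Spin(7)$-structures whose distinguished submanifolds are all minimal. Particular second-order constraints were analysed in [4, 15]. To our knowledge, no classification valid in all dimensions was known, even for faces of constant calibrations.

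### 1.2 Rich systems

All considerations are local and real-analytic. Let $J^l$ be the space of $l$-jets of $n$-dimensional submanifolds of $\mathbb R^{n+m}$. By a *system* of order $k$ we mean a connected submanifold $\Sigma\subset J^k$ that is involutive in the sense of Cartan. We use the following standard consequences of involutivity [6]:

- the prolongations $\Sigma_l\subset J^l$ are cut out, with constant rank, by the derivatives of the equations;
- the projections $\Sigma_{l+1}\to\Sigma_l$ are surjective submersions;
- every point of $\Sigma_l$ is the jet of a solution.

By the Cartan–Kuranishi theorem, an arbitrary analytic system reduces to an involutive one near its regular solutions. We assume no invariance under Euclidean motions.

A system is *minimal* if all its solutions are minimal submanifolds. A minimal system is *rich* if its Cartan character $s_{n-1}$ is positive, so that its solutions depend on $s_{n-1}>0$ functions of $n-1$ variables. A statement holds for a *generic solution* if it holds for all germs of solutions whose infinite jets lie in some open dense subset of $\Sigma_\infty$.

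### 1.3 Hermitian symmetric cones

Let $F$ be a Hermitian symmetric space of compact type, possibly reducible, of complex dimension $n-1$. Normalise its metric by $\mathrm{Ric}=(n-1)g_F$. Its Killing potentials are eigenfunctions of the Laplacian with eigenvalue $2(n-1)$, and their Hessians are $J$-invariant. They give the *standard embedding* of $F$ as an adjoint orbit in the Lie algebra $\mathfrak k$ of its isometry group. This embedding is isometric, has $J$-invariant second fundamental form, and is minimal in the unit sphere [12, 20]. Set
$$Y_F=\{(t,\rho\,y):\ t\in\mathbb R,\ \rho>0,\ y\in F\}\subset\mathbb R\oplus\mathfrak k .$$
The induced metric is
$$dt^2+d\rho^2+\rho^2g_F=\rho^2(g_{H^2}+g_F).$$
Thus $Y_F$ is conformal to the Kähler manifold $H^2\times F$, and we may speak of its Lagrangian submanifolds. They have dimension $n$.

**Example.** For $F=\mathbb{CP}^{n-1}$ we have $Y_F\subset\mathbb R^{n^2}$. For $n=3$ there is one more case, $F=S^2\times S^2$, which gives the hypersurface $\mathbb R\times\{|x'|=|x''|\}$ in $\mathbb R\times\mathbb R^3\times\mathbb R^3$.

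### 1.4 Summary of the main results

**Theorem 1.** *Let $n\ge3$ and let $\Sigma$ be a rich minimal system of any order. Then $s_{n-1}=2r$ is even, and a generic solution is of one of the following kinds.*

*(a) It lies in an affine subspace of dimension $n+r$.*

*(b) It is special Lagrangian in an affine subspace $\mathbb R^{2n}\cong\mathbb C^n$, and $r=1$.*

*(c) It is coassociative ($r=1$) or associative ($r=2$) in an affine subspace $\mathbb R^7$, or Cayley ($r=2$) in an affine subspace $\mathbb R^8$.*

*(d) It is congruent to a minimal Lagrangian submanifold of some $Y_F$, and $r=1$.*

Case (a) is the trivial one, since the minimal submanifolds of $\mathbb R^{n+r}$ already depend on $2r$ functions. Case (d) does occur.

**Theorem 2.** *For every $F$, the minimal Lagrangian submanifolds of $Y_F$ are minimal in $\mathbb R\oplus\mathfrak k$ and form a rich system with $s_{n-1}=2$. For $n\ge3$ a generic one lies in no affine subspace of dimension $2n$.*

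**Corollary.** *Let $n\ge3$.*

*(i) Suppose that a rich minimal system has order one, or that all its solutions are calibrated by one calibration, not necessarily constant. Then only cases (b) and (c) occur.*

*(ii) A connected involutive $m$-subset with $s_{n-1}>0$ is an open part of the special Lagrangian, associative, coassociative or Cayley face of a linear subspace.*

In Sect. 2 we show that the high-frequency waves admitted by $\Sigma$ are closed under resonant interaction. Tests based on interacting waves are familiar in the theory of integrable systems [10, 21]. Here the test leaves five possible symbols (Sect. 3). In Sect. 4 we show that the corresponding $G$-structure, which a priori depends on high derivatives of the solution, obeys the calculus of a structure on an ambient manifold. Its structure equations are solved in Sect. 5, which proves Theorem 1. Theorem 2 and the Corollary are proved in Sect. 6.

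Throughout, $n\ge3$ and $\Sigma$ is rich and minimal. We start from an arbitrary open subset of $\Sigma_\infty$ and shrink it finitely many times without further mention. The Euclidean product $\langle\,,\rangle$ is extended complex bilinearly.

## 2 Waves and their interactions

### 2.1 The symbol

Take coordinates $(y,u)$ in which submanifolds are graphs $u=u(y)$. For a function $f$ on a jet space, let $f'$ denote its linearisation, a row of operators in total derivatives.

Let $\mathcal N$ consist of the linearisations of the functions vanishing on $\Sigma_\infty$. We consider it either over $\Sigma_\infty$ or along one solution. It is a left module over scalar differential operators. If $E_j=0$ are the equations of $\Sigma$, then for $l\ge k$ the elements of $\mathcal N$ of order $\le l$ are combinations of the $\partial^IE_j'$ with $|I|\le l-k$. The module $\mathcal N$ contains the rows of the Jacobi operator $L$, whose principal part is the Laplacian $\Delta$.

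At a point of $\Sigma$, let $x$ be the base point, $P$ the tangent plane and $N=P^\perp$. We identify covectors with vectors of $P$, and vertical vectors with their projections to $N$. Let $\mathcal Q\subset\mathbb P(P_{\mathbb C})$ be the quadric $\langle\xi,\xi\rangle=0$. Let $K_\xi\subset N_{\mathbb C}$ be the common kernel of the symbols $\sigma_j(\xi)$ of the $E_j'$, and let $r$ be its dimension for generic $\xi\in\mathcal Q$.

The symbol module of $\Sigma$ defines a sheaf of rank $r$ on $\mathcal Q$. Its Hilbert polynomial therefore has leading term $2r\,l^{n-2}/(n-2)!$, so $s_{n-1}=2r$ and $r\ge1$. We regard $K$ as a rational map $\mathcal Q\dashrightarrow\mathrm{Gr}(r,N_{\mathbb C})$. It satisfies $K_{\bar\xi}=\overline{K_\xi}$, and it is annihilated by the principal symbol of every element of $\mathcal N$.

Choose $m-r$ equations $E_\alpha$ and a maximal minor $\pi(\xi)$ of their symbols that does not vanish identically on $\mathcal Q$. If $r=m$, put $\pi=1$. A nonzero null vector is *admissible* if $\pi(\xi)\ne0$. Let $\Pi$ be a scalar operator with principal symbol $\pi$, of order $d$.

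Suppose that the symbol of a row operator $A$ of order $\le l$ annihilates $K$. By Cramer's rule, its product with $\pi$ is a combination of the $\sigma_\alpha$ modulo $\langle\xi,\xi\rangle$. Hence
$$\Pi A=\sum C_\alpha E'_\alpha+\tilde AL+A_1,\qquad \operatorname{ord}C_\alpha\le l+d-k,\quad \operatorname{ord}A_1\le l+d-1. \tag{1}$$

### 2.2 Waves

A *wave* along a solution $M$ is a formal series
$$\nu=e^{\lambda S}\big(w+\lambda^{-1}w^{(1)}+\lambda^{-2}w^{(2)}+\cdots\big)$$
annihilated by $\mathcal N$. The phase and the coefficients are complex-valued analytic germs on $M$, and $dS$ is null and admissible. Exponential factors are omitted in estimates such as $O(\lambda^e)$.

**Lemma 1.** *For every admissible $\xi$ and every $w\in K_\xi$ at a point of $M$, there is a wave with these initial values of $dS$ and of the leading coefficient. It can be chosen to depend holomorphically on $(\xi,w)$.*

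**Proof.** Solve $\langle dS,dS\rangle=0$ with the given initial covector. The equation $L\nu=0$ is a sequence of transport equations along the rays of $S$, so the coefficients of $\nu$ can be prescribed on a hypersurface transversal to the rays. Since the $\sigma_\alpha(dS)$ are independent, we can choose these data successively so that $E'_\alpha\nu=0$ on the hypersurface.

Suppose that $\mathcal N\nu\neq0$. Let $e$ be the largest integer such that $A\nu=O(\lambda^{l-e})$ for all $l$ and all $A\in\mathcal N$ of order $\le l$. Let $a_\alpha$ be the coefficient of $\lambda^{k-e}$ in $E'_\alpha\nu$. By (1), the coefficient of $\lambda^{l-e}$ in every such $A\nu$ is a linear combination of the $a_\alpha$.

Apply this to $A=\Delta E'_\alpha-E'_\alpha L$, which has order $\le k+1$. We obtain a homogeneous linear system
$$\langle dS,da_\alpha\rangle=\sum c_{\alpha\beta}a_\beta$$
with zero initial data. So all $a_\alpha$ vanish, contrary to the maximality of $e$. ∎

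For a function $f$ on $\Sigma_\infty$ put $\delta f=f'\nu$. At each point of $M$, the coefficient of any power of $\lambda$ in $\delta$ is a complex tangent vector to $\Sigma_\infty$.

Let $A$ be an operator over $\Sigma_\infty$ such that $A\nu=O(\lambda^e)$ for all waves along all solutions. If its order exceeds $e$, its symbol annihilates $K$ by Lemma 1. Iterating (1), we find $j$ such that
$$\Pi^jA=A_0\ \bmod\mathcal N,\qquad \operatorname{ord}A_0\le jd+e. \tag{2}$$

### 2.3 Interaction of two and three waves

Use the *tubular chart* of $M$, in which nearby submanifolds are graphs of normal fields $u$. The induced metric is $(1-A_u)^2+\langle\nabla u,\nabla u\rangle$, where $A_u$ is the shape operator of $M$. The Euler–Lagrange equation of the volume therefore has the form
$$Lu+L_2(u,u)+L_3(u,u,u)+\dots=0. \tag{3}$$
Each term of $L_2$ contains at most two derivatives, and each term of $L_3$ at most four. In an orthonormal frame, the four-derivative part of $L_3$ is $-\langle u_i,u_j\rangle u_{ij}$, up to terms containing $\Delta u$.

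Let $\nu_i$ be waves with parameters $\lambda_i$, covectors $\xi_i=dS_i$ and leading coefficients $w_i$. Assume that $c_{ij}=\langle\xi_i,\xi_j\rangle\ne0$ for $i\ne j$. Let $\varepsilon_i$ be commuting variables with $\varepsilon_i^2=0$.

**Lemma 2.** *(i) The system $\Sigma$ has a formal solution $\varepsilon_1\nu_1+\varepsilon_2\nu_2+\varepsilon_1\varepsilon_2\chi_{12}$. Here $\chi_{12}$ is $e^{\lambda_1S_1+\lambda_2S_2}$ times a series in the monomials $\lambda_1^a\lambda_2^b$ with*
$$a\le1,\qquad b\le1,\qquad a+b\le0. \tag{4}$$

*(ii) Take three waves with $\lambda_i=\lambda$, and let their initial covectors vary independently in the null cone. Let $\mathcal O$ be the ring of holomorphic germs in $y$ and these parameters. Put $\xi=\xi_1+\xi_2+\xi_3$, $z=\langle\xi,\xi\rangle$ and*
$$\Gamma=\sum_{\rm cyc}\langle w_1,w_2\rangle\,c_{13}c_{23}\,w_3 .$$
*Then $\Sigma$ has a formal solution $\sum\varepsilon_i\nu_i+\sum_{i<j}\varepsilon_i\varepsilon_j\chi_{ij}+\varepsilon_1\varepsilon_2\varepsilon_3\chi$, where $\chi$ has coefficients in $\mathcal O[1/z]$ and*
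$$\chi=2\lambda^2\,\Gamma/z+O(\lambda).$$
*For every $A\in\mathcal N$, the coefficients of $A\chi$ lie in $\mathcal O$.*

**Proof.** We first solve (3). In (i), $L$ acts as $2c_{12}\lambda_1\lambda_2\big(1+O(\lambda_1^{-1})+O(\lambda_2^{-1})\big)$. It is invertible, and the bound on $L_2$ gives (4). In (ii), $L$ acts as $\lambda^2z+O(\lambda)$, the terms $L_2(\nu_i,\chi_{jk})$ are $O(\lambda^2)$, and $L_3$ contributes $-2\lambda^4\Gamma+O(\lambda^3)$. This gives $\chi$.

We now show that these series solve $\Sigma$, first in case (i) and then in case (ii). In case (i), estimates refer to the total degree. Let $E$ vanish on $\Sigma_\infty$. All coefficients of $E(u)$ are already known to vanish, except the top one in the $\varepsilon_i$. Writing $E$ as a combination of independent equations of some $\Sigma_l$, we see that the top coefficient depends only on $E'$ along $M$. Denote it by $\Psi(E')$. The map $\Psi$ is a homomorphism of modules over differential operators, and it kills the rows of $L$.

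If $\Psi\ne0$, there is a least $e$ such that $\Psi(A)=O(\lambda^{l+e})$ for all $l$ and all $A\in\mathcal N$ of order $\le l$. But
$$\Delta\Psi(A)=\Psi(\Delta A-AL)=O(\lambda^{l+1+e}),$$
while $\Delta$ raises the degree by exactly two. This contradicts the choice of $e$. Hence $\Psi=0$.

Finally, $\Psi(E')=0$ expresses $E'\chi$ through the $\nu_i$ and $\chi_{ij}$, whose coefficients lie in $\mathcal O$. ∎

Call a triple of null vectors *resonant* if all $c_{ij}\ne0$ and $z=0$. The leading coefficient of $E'_j\chi$ is $2\sigma_j(\xi)\Gamma/z$, and it has no pole. Therefore, for resonant triples with $\xi_1,\xi_2,\xi_3,\xi$ admissible,
$$w_i\in K_{\xi_i}\quad\Longrightarrow\quad\Gamma\in K_{\xi_1+\xi_2+\xi_3}. \tag{5}$$

## 3 Classification of symbols

**Proposition 1.** *Up to $O(P)\times O(N)$, the map $K$ is one of the following, where $N'\subset N$ is a real subspace.*

- *Flat type: $K_\xi=N'_{\mathbb C}$.*
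- *Lagrangian type: $N'\cong P$ and $K_\xi=\mathbb C\xi$.*
- *Coassociative type: $n=4$, $N'\cong\Lambda^2_+P$ and $K_\xi=\{w:\xi\wedge w=0\}$.*
- *Associative and Cayley types: $n=3$ and $n=4$ respectively, $N'\cong\mathbb R^4$ is a real spinor or half-spinor module, and $K_\xi$ is the kernel of Clifford multiplication by $\xi$.*

**Proof.** Suppose that $K$ is not constant. Restrict it to a generic conic $\xi(t)$ in $\mathcal Q$, parametrised so that $\langle\xi(t),\xi(t')\rangle=(t-t')^2$. Put $t_{ij}=t_i-t_j$. Four points of the conic satisfy $\sum_i\xi(t_i)/\prod_{j\ne i}t_{ij}=0$. With $t_4=t$, condition (5) becomes
$$\sum_{\rm cyc}\langle w_1,w_2\rangle\,t_{13}t_{23}\,(t-t_1)(t-t_2)\,w_3\in K(t),\qquad w_i\in K(t_i). \tag{6}$$

For $t_2=t_1$ this gives $\langle w_1,w_2\rangle w_3\in K(t)$. As $K$ is not constant, all $K_\xi$ are isotropic. The pairing of $K_\xi$ with $K_{\bar\xi}=\overline{K_\xi}$ is non-degenerate. So the pairing of $K_\xi$ with $K_\eta$ is non-degenerate for generic $\xi,\eta$, and then $K_\xi\cap K_\eta=0$.

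*The case $r=1$.* The left-hand side of (6) is nonzero at $t=t_3$, so $K$ has degree at most two on the conic. Degree one would give an isotropic line in $\mathbb P(N_{\mathbb C})$, which is excluded by the pairing. Hence $K$ is given by sections of a line bundle of degree two on conics. This bundle is $\mathcal O_{\mathcal Q}(1)$, or else $n=4$, $\mathcal Q=\mathbb P^1\times\mathbb P^1$, and it is $\mathcal O(2,0)$ or $\mathcal O(0,2)$.

Thus $K$ is the image of the Lagrangian or coassociative model under a complex linear map. Isotropy and non-degeneracy of the pairing show that this map is conformal with nonzero factor. The reality of $K$ shows that a multiple of it is a real isometric embedding.

*The case $r\ge2$.* Put $\varpi(w_1,w_2)=\langle w_1,\dot w_2(t_1)\rangle$, where $w_2(t)$ is any section of $K$ extending $w_2$. By isotropy, this is a well-defined skew form on $K(t_1)$. Dividing (6) by $t_{12}$ and letting $t_2\to t_1$, we obtain
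$$\varpi(w_1,w_2)\,t_{13}(t-t_1)\,w_3+(t-t_3)\big(\langle w_1,w_3\rangle w_2-\langle w_2,w_3\rangle w_1\big)\in K(t).$$
If $\varpi$ vanished on two independent vectors, they would lie in every $K(t)$, which is impossible. So $r=2$. The same formula then shows that $K(t)$ runs once through a ruling of the null quadric in $\mathbb P(K(t_1)\oplus K(t_3))$.

Three generic points of $\mathcal Q$ lie on a conic. Therefore all $K_\xi$ lie in one four-dimensional space $N'_{\mathbb C}$, and $K$ is a map $\mathcal Q\dashrightarrow\mathbb P^1$ of degree one on conics. Such a map exists only for $n=3$, where it is an isomorphism, and for $n=4$, where it is a projection onto a factor followed by an isomorphism. These isomorphisms commute with the antipodal real structures, so any two of them differ by an element of $SO(N')$. This gives the last two types. ∎

The non-flat types are the symbols of the linearised Harvey–Lawson equations [13, 18]. Put $V=P\oplus N'$. In these cases let $\Phi$ be the corresponding calibration on $V$, and let $X_\Phi=G\cdot P$ be its face. In the flat case let $\Phi$ be the volume form of $V$, with $G=SO(V)$ and $X_\Phi=\mathrm{Gr}(n,V)$.

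In all cases $X_\Phi$ is a totally geodesic symmetric subspace of the Grassmannian, and
$$T_PX_\Phi\otimes\mathbb C=\operatorname{span}\{\xi\otimes w:\ \xi\in\mathcal Q,\ w\in K_\xi\}. \tag{7}$$
The skew endomorphisms of $V$ that extend elements of $T_PX_\Phi$ preserve $\Phi$.

By (7), $(P,K)$ determines $X_\Phi$, and hence determines $\Phi$ once orientations are fixed. In orthonormal frames, $K$ varies analytically in finitely many compact orbits of $O(n)\times O(m)$. So the type is locally constant, and $\Phi$ is an analytic function on an open subset of $\Sigma$. From now on $K$ denotes the homogeneous vector bundle on $\mathcal Q$ given by Proposition 1.

## 4 Slow functions

### 4.1 The gradient of a slow function

**Definition.** A function $f$ on an open subset of $\Sigma_\infty$ is *slow* if $\delta f=O(1)$ for all waves along all solutions.

A change of chart changes $\delta$ by a total derivative with coefficients $O(1)$, so this notion is invariant. Analytic functions of slow functions are slow. The position $x$ is slow. The tangent plane is not, since $\delta P=\lambda\,\xi\otimes w+O(1)$.

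**Lemma 3.** *The function $\Phi$ is slow.*

**Proof.** Work in the tubular chart. By Lemma 2(i),
$$(\delta_1E'_\alpha)\nu_2+E'_\alpha\chi_{12}=0 .$$
The second term has total degree at most $k$. The coefficient of $\lambda_2^k$ therefore gives $(\delta_1\sigma_\alpha)(\xi_2)w_2=O(1)$, for generic $\xi_2$ and all $w_2\in K_{\xi_2}$. The variation of the induced metric is also $O(1)$.

Let $v$ be the coefficient of $\lambda_1^j$ in $\delta_1$, where $j\ge1$. We have shown that $v$ does not move the variety $\mathcal K=\{(\xi,w):w\in K_\xi\}$, written in the coordinates of the chart. It moves $P$ by $\xi_1\otimes w_1$ if $j=1$, and not at all if $j>1$. To first order, the identification of the coordinates $(\xi,w)$ with $P\times N$ changes by the skew extension of this element. That rotation preserves $\Phi$.

It follows that $v\Phi=\gamma\cdot\Phi$ for some $\gamma\in(\mathfrak{so}(P)\oplus\mathfrak{so}(N))_{\mathbb C}$ tangent to $\mathcal K$. The real and imaginary parts of $\gamma$ preserve $K$, and hence $\Phi$. So $v\Phi=0$. ∎

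**Lemma 4.** *For every real slow function $f$ there is a unique analytic function $\nabla f$ with values in $V$ such that $df=\langle\nabla f,dx\rangle$ along solutions and*
$$\delta f=\langle\nabla f,\delta x\rangle+O(\lambda^{-1}).$$

**Proof.** By (2), $\Pi^jf'=A_0\bmod\mathcal N$, where $A_0$ has symbol $a$ of degree $jd$. In the tubular chart the leading coefficient of $\delta f$ is $\sigma(\xi)w$, where $\sigma=a/\pi^j$ is a rational section of $K^*$.

For each type $H^0(\mathcal Q,K^*)=(N'_{\mathbb C})^*$. Indeed, $K^*$ is trivial, or is $\mathcal O_{\mathcal Q}(1)$, or is the pull-back of $\mathcal O(2)$ or $\mathcal O(1)^{\oplus2}$ from $\mathbb P^1$. So it suffices to prove that $\sigma$ has no poles. Reality and analyticity of $\nabla f$ then follow from those of $a$ and $\pi$.

Take a resonant triple of admissible vectors; their sum need not be admissible. The germ $z$ is prime in $\mathcal O$ and does not divide $\pi(\xi)$. Hence multiplication by $\pi(\xi)$ is injective on $\mathcal O[1/z]/\mathcal O$. By Lemma 2(ii),
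$$\Pi^j(f'\chi)=A_0\chi$$
modulo series with coefficients in $\mathcal O$. Consequently $f'\chi$ has degree at most two modulo such series, and its $\lambda^2$-coefficient $g$ satisfies $\pi^jg=2a\Gamma/z\bmod\mathcal O$. It follows that $zg\in\mathcal O$. Thus $\sigma(\xi)\Gamma=zg/2$ is holomorphic on $\{z=0\}$.

Now fix any nonzero null $\xi$. The resonant triples with sum $\xi$ are parametrised by a generic null vector $\xi_3$ and a generic null direction $[\xi_1]$. They form an irreducible variety whose generic member, by symmetry, consists of admissible vectors.

The corresponding vectors $\Gamma$ span $K_\xi$. To see this, note that $\Gamma\not\equiv0$ by (6). The complexified stabiliser of $(P,\Phi)$ is transitive on nonzero null vectors, and the stabiliser of $\xi$ in it acts irreducibly on $K_\xi$.

The sum map from resonant triples to the null cone is a submersion. Taking local sections, we obtain a holomorphic frame of $K$ near $\xi$ on which $\sigma$ is holomorphic. ∎

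**Lemma 5.** *If $f$ is slow, then so is $\nabla f$.*

**Proof.** The component of $\delta\nabla f$ orthogonal to $V$ is $O(1)$, because $V$ is slow. Put $\alpha=f'-\langle\nabla f,x'\rangle$, so that $\alpha\nu=O(\lambda^{-1})$. For a total derivative $D_i$, varying $D_if=\langle\nabla f,D_ix\rangle$ gives
$$\langle\delta\nabla f,D_ix\rangle=D_i(\alpha\nu)+\langle D_i\nabla f,\delta x\rangle=O(1).$$
It remains to treat the component in $N'$.

Take the operator $\alpha$ along $\varepsilon_1\nu_1$ and apply it to $\nu_2+\varepsilon_1\chi_{12}$. Let $\gamma_{12}$ be the coefficient of $\varepsilon_1$ in the result, and define $\gamma_{21}$ symmetrically. The second variations of $f$ and $x$ are symmetric, so
$$\gamma_{21}-\gamma_{12}=\langle\delta_1\nabla f,\delta_2x\rangle-\langle\delta_2\nabla f,\delta_1x\rangle. \tag{8}$$
By (2), $\Pi^j\alpha=A_0\bmod\mathcal N$ with $\operatorname{ord}A_0\le jd-1$. Lemma 2(i) gives
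$$\Pi^j\gamma_{12}=-(\delta_1\Pi^j)(\alpha\nu_2)+(\delta_1A_0)\nu_2+A_0\chi_{12}.$$
The first two terms have degree at most $jd-1$ in $\lambda_2$. By (4), the last has degree at most $jd$, and its coefficient of $\lambda_2^{jd}$ is $O(\lambda_1^{-1})$. Hence $\gamma_{12}$ contains no monomial $\lambda_1^a\lambda_2^b$ with $a,b\ge0$. The same holds for $\gamma_{21}$.

The coefficients of $\lambda_1^a\lambda_2^0$, $a\ge1$, in (8) now give $\langle\delta_1\nabla f,w_2\rangle=O(1)$. The vectors $w_2$ span $N'_{\mathbb C}$, which proves the lemma. ∎

### 4.2 Exterior calculus

Choose an orthonormal frame $e_a$ of $V$ as a function of $\Phi$, with dual frame $\theta^a$. By Lemmas 3–5, the operators $\partial_af=\langle\nabla f,e_a\rangle$ are derivations of the algebra of slow functions. They obey the chain rule, and $\partial_ax=e_a$.

For a form $\gamma$ on $V$ with slow coefficients, extended by zero on $V^\perp$, put $d\gamma=\theta^a\wedge(\partial_a\gamma)|_V$. In particular, $dx=e_a\theta^a$ and $d\theta^a=\langle de_a\wedge dx\rangle$. On each solution this operator restricts to the ordinary exterior derivative.

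**Lemma 6.** *Let $f$ be a finite collection of slow functions that includes $\Phi$. Near a generic point, the values of $P$ on each level set of $f$ fill an open subset of $X_\Phi$. Consequently, an algebraic relation between $f$ and $P$ that holds on $\Sigma_\infty$ holds for every plane of $X_\Phi$.*

**Proof.** The coefficient of $\lambda$ in $\delta$ is a tangent vector that annihilates $f$ and moves $P$ by $\xi\otimes w$. By (7), these elements span $T_PX_\Phi\otimes\mathbb C$. The first claim follows from the constant rank theorem. The second follows because $X_\Phi$ is connected and analytic. ∎

For slow $f$, the form $d^2f$ vanishes on $P$, and hence on all planes of $X_\Phi$. In the flat and exceptional types every two-plane of $V$ lies in a plane of $X_\Phi$. In the Lagrangian type this is true of every two-plane isotropic for the Kähler form $\omega$ of $V$. We conclude:

**Proposition 2.** *For slow $f$ we have $d^2f=0$ in the flat and exceptional types. In the Lagrangian type $d^2f$ is a multiple of $\omega$.*

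## 5 Structure equations and proof of Theorem 1

### 5.1 Linear conditions

Let $h(u,v)$ be the component of $\partial_uv$ orthogonal to $V$, where $u,v$ are slow sections of $V$. On $P$ it is a component of the second fundamental form of a minimal submanifold. Lemma 6 gives the first two of the following conditions.

**(A)** On every plane of $X_\Phi$, the form $h$ is symmetric and trace-free.

**(B)** If a slow form vanishes on all planes of $X_\Phi$, then so does its differential.

**(C)** In the non-flat types, $\iota_wd\Phi$ vanishes on all planes of $X_\Phi$, for every $w\in V$.

To prove (C), regard $w$ as a constant vector. Since $P$ maximises $\Phi$ on the Grassmannian, we have $(\partial_w\Phi)(P)=0$ and $\iota_w\Phi|_M=\iota_{w^\top}\mathrm{vol}_M$. The latter form is closed because $M$ is minimal. Cartan's formula $\partial_w\Phi=d\iota_w\Phi+\iota_wd\Phi$ gives $\iota_wd\Phi|_P=0$, and Lemma 6 applies.

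### 5.2 The flat and exceptional types

By (A), $h$ is symmetric. The trace-free symmetric forms on $V$ form an irreducible $G$-module, so the projections onto planes of $X_\Phi$ span $S^2V$. Hence $h=0$, and $V$ is constant along solutions. In the flat type this is case (a).

In the exceptional types, choose the frame $e_a$ as a function of $V$ alone. Then $de_a=0$, and the $\partial_a$ commute by Proposition 2. At any point, $\Phi$, $\partial_a\Phi$ and $\partial_a\partial_b\Phi$ therefore form the two-jet of a $G$-structure compatible with the flat metric of $V$. We show that its torsion vanishes. The linear part of the argument is close to [1].

*Cayley type.* The four-forms vanishing on all Cayley planes form a $Spin(7)$-module. It consists of self-dual forms, since the anti-self-dual forms are irreducible and do not all vanish on $P$. A self-dual form annihilated by $\iota_w$, $w\ne0$, is zero. So (C) gives $d\Phi=0$. By [11], $d\Phi$ determines the torsion pointwise, so the torsion vanishes.

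For a $G_2$-structure $(\varphi,\psi=*\varphi)$ we use the following facts from [5]. The torsion is determined by forms $\tau_0,\dots,\tau_3$ with
$$d\varphi=\tau_0\psi+3\tau_1\wedge\varphi+*\tau_3,\qquad d\psi=4\tau_1\wedge\psi+\tau_2\wedge\varphi,$$
where the summands lie in distinct irreducible components. If $\tau_1=\tau_3=0$, the scalar curvature is $\frac{21}{8}\tau_0^2-\frac12|\tau_2|^2$. The decompositions $35=1+7+27$ of $\Lambda^3$ and $\Lambda^4$ show that the three-forms vanishing on all associative planes are the $\iota_a\psi$, and that the four-forms vanishing on all coassociative planes are the $a\wedge\varphi$.

*Coassociative type.* By (C), $\iota_wd\psi=a\wedge\varphi$ for some covector $a$, so $a(w)\varphi=a\wedge\iota_w\varphi$. For $w\ne0$ this forces $a=0$, because $\varphi$ has no linear factor and $\iota_w\varphi$ has rank six. Hence $d\psi=0$. Condition (B) applied to $\varphi$ gives $\tau_0=\tau_3=0$.

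*Associative type.* By (C), $\iota_wd\varphi=\iota_{a(w)}\psi$. Contracting with $w$ shows that $a(w)$ is proportional to $w$. Thus $d\varphi=\tau_0\psi$. Differentiating gives $d\tau_0\wedge\psi+\tau_0\tau_2\wedge\varphi=0$, so $\tau_0\tau_2=0$. The scalar curvature is zero, and therefore $\tau_0=\tau_2=0$.

In all three types $\Phi$ is constant along solutions. This is case (c).

### 5.3 The Lagrangian type

Choose a frame $e_\alpha$ of $(1,0)$-vectors with $\langle e_\alpha,\bar e_\beta\rangle=\delta_{\alpha\beta}$, so that
$$dx=e_\alpha\theta^\alpha+\bar e_\alpha\bar\theta^\alpha,\qquad \omega=i\theta^\alpha\wedge\bar\theta^\alpha,\qquad \Phi=2^{n/2}\operatorname{Re}\Omega,\qquad\Omega=\theta^1\wedge\dots\wedge\theta^n .$$
Repeated indices are summed. Write
$$de_\alpha=\phi^\beta_\alpha e_\beta+\kappa_{\beta\alpha}\bar e_\beta+h_\alpha ,$$
where $\phi$ is anti-Hermitian, $\kappa$ is skew, and $h_\alpha$ takes values in $V^\perp_{\mathbb C}$. Let $D$ be the covariant differential defined by $\phi$ and by projection onto $V^\perp$. A comma denotes its components, as in $Df=f_{,\mu}\theta^\mu+f_{,\bar\mu}\bar\theta^\mu$. Then $D\bar\theta^\alpha=-\kappa_{\alpha\beta}\wedge\theta^\beta$, and
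$$d\omega=i\bar\kappa_{\alpha\beta}\wedge\bar\theta^\alpha\wedge\bar\theta^\beta+\text{c.c.},\qquad d\Omega=-\operatorname{tr}\phi\wedge\Omega-\bar\kappa_{\alpha\beta}\wedge\bar\theta^\beta\wedge\iota_{e_\alpha}\Omega. \tag{9}$$

**Lemma 7.** *We have*
$$h_\alpha=h_{\alpha\gamma}\bar\theta^\gamma,\qquad h=s+i\zeta I,\qquad \operatorname{tr}\phi=(n-1)(b-\bar b),$$
$$\kappa_{\alpha\beta}=b_\alpha\bar\theta^\beta-b_\beta\bar\theta^\alpha+\epsilon_{\alpha\beta\gamma}T_{\nu\gamma}\theta^\nu .$$
*Here $b=b_\alpha\theta^\alpha$, $\zeta\in V^\perp$, and $s$ is a trace-free Hermitian matrix with values in $V^\perp$. The term with $T$ is present only for $n=3$. In that case $T=\tau I+iU$, with $\tau$ real and $U$ trace-free Hermitian.*

**Proof.** By (A), the skew part of $h$ is a multiple of $\omega$. The projections onto special Lagrangian planes span the identity and the antilinear symmetric maps. So the symmetric part of $h$ is $J$-invariant and trace-free. This gives the form of $h$.

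By (B), $d\omega$ is divisible by $\omega$, up to a real multiple of $\operatorname{Im}\Omega$ when $n=3$. By (9), the $(0,1)$-part of $\kappa$ has the stated form. Moreover, for $n\ge4$ the totally skew component of its $(1,0)$-part vanishes. For $n=3$ we have $d\omega=4\operatorname{Im}(\operatorname{tr}T\cdot\Omega)$ modulo $\omega$, so $\operatorname{tr}T$ is real.

Write the $(n+1)$-form $d\operatorname{Re}\Omega$ as $\omega\wedge\gamma$. By (C), $\gamma$ vanishes on all isotropic $(n-1)$-planes, so it is divisible by $\omega$. Hence $d\operatorname{Re}\Omega$ is divisible by $\omega^2$. Its $(n,1)$-part therefore vanishes, which gives $\operatorname{tr}\phi$.

By (9), the $(n-1,2)$-part of $d\Omega$ is equivalent to the $(1,0)$-part of $\kappa$, and multiples of $\omega^2$ correspond to totally skew tensors. For $n\ge4$ this part of $\kappa$ thus vanishes. For $n=3$ the $(2,2)$-part of $d\Omega$ is $\omega\wedge iT^*_{\gamma\nu}\theta^\gamma\wedge\bar\theta^\nu$, so the Hermitian part of $T$ is scalar. ∎

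Write $\equiv$ for equality modulo $\omega$. The components of $d^2e_\alpha\equiv0$ give
$$D\kappa_{\beta\alpha}+\langle h_\alpha\wedge h_\beta\rangle\equiv0, \tag{10}$$
$$Dh_\alpha-\kappa_{\beta\alpha}\wedge\bar h_\beta\equiv0, \tag{11}$$
$$d\operatorname{tr}\phi+\kappa_{\alpha\beta}\wedge\bar\kappa_{\alpha\beta}+\langle h_\alpha\wedge\bar h_\alpha\rangle\equiv0. \tag{12}$$
Define matrices $p,q,B,s^2,s_\zeta$ by
$$Db_\alpha=b_\alpha b+p_{\alpha\gamma}\theta^\gamma+q_{\alpha\gamma}\bar\theta^\gamma,\qquad B_{\alpha\gamma}=b_\alpha\bar b_\gamma,$$
$$(s^2)_{\alpha\gamma}=\langle s_{\alpha\beta},s_{\beta\gamma}\rangle,\qquad s_\zeta=\langle s,\zeta\rangle ,$$
and put $|b|^2=\operatorname{tr}B$. Modulo scalars, the $(1,1)$-parts of $db$ and $\kappa_{\alpha\beta}\wedge\bar\kappa_{\alpha\beta}$ have matrices $B-q$ and $2B+2TT^*$. So (12) implies that
$$2nB-(n-1)(q+q^*)-s^2+2TT^*\quad\text{is scalar}. \tag{13}$$
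All these equations are covariant. At a point where $b\neq0$ we use a frame with $(b_\alpha)=(|b|,0,\dots,0)$.

### 5.4 The additional torsion in dimension three

**Lemma 8.** *If $n=3$, then $T=0$.*

**Proof.** Suppose that $T\ne0$ on an open set. Put $\Theta_\mu=\frac12\epsilon_{\mu\alpha\beta}\theta^\alpha\wedge\theta^\beta$ and $R=2\tau I-iU$. Then $D\bar\theta^\alpha\equiv-b\wedge\bar\theta^\alpha+R_{\alpha\mu}\Theta_\mu$.

*Step 1: $h=0$.* The $(2,0)$-part of (11) is $(hR)_{\alpha\mu}=\epsilon_{\alpha\gamma\beta}\epsilon_{\mu\nu\sigma}T_{\nu\gamma}h^*_{\sigma\beta}$. For the component along any real vector of $V^\perp$, this reads
$$3\tau s+2\zeta U+4i\tau\zeta I-i\big(2sU+Us-\operatorname{tr}(Us)I\big)=0 .$$
The Hermitian part is $3\tau s+2\zeta U=\frac i2[s,U]$. The two sides are orthogonal for the trace form, so both vanish. The anti-Hermitian part then shows that $\tau\zeta=0$ and that $sU$ is scalar.

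If $sU\ne0$, then $\operatorname{tr}U=\operatorname{tr}U^{-1}=0$, whence $\operatorname{tr}U^2=0$, which is absurd. So $sU=0$. If $\tau\ne0$, we get $\zeta=0$ and $s=0$. If $\tau=0$, then $U$ has rank at least two. Hence $\zeta=0$, and the trace-free Hermitian matrix $s$ has rank at most one, so $s=0$.

*Step 2: the form of $U$ and $q$.* Equation (10), contracted with $\epsilon_{\gamma\alpha\beta}$, becomes
$$\epsilon_{\gamma\alpha\beta}\big[(p_{\alpha\nu}\theta^\nu+q_{\alpha\nu}\bar\theta^\nu)\wedge\bar\theta^\beta+b_\alpha R_{\beta\mu}\Theta_\mu\big]+\big(DT_{\nu\gamma}-(2b-\bar b)T_{\nu\gamma}\big)\wedge\theta^\nu+(R^*T)_{\mu\gamma}\bar\Theta_\mu\equiv0. \tag{14}$$
Its $(0,2)$-part gives $q-(\operatorname{tr}q)I=R^*T$, that is,
$$q=\big(\tfrac12\operatorname{tr}U^2-\tau^2\big)I-U^2+3i\tau U .$$
By (13), $B+U^2$ is scalar. If $b$ vanishes identically, then $U=0$ and $q=0$, so $T=0$.

We may therefore assume $b\ne0$. Since $U$ is trace-free and $B+U^2$ is scalar, in a suitable frame $U=\operatorname{diag}(0,|b|,-|b|)$. Thus, identically,
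$$U_{\alpha\gamma}b_\gamma=0,\qquad \operatorname{tr}U^2=2|b|^2,\qquad q=B-\tau^2I+3i\tau U. \tag{15}$$

*Step 3: a contradiction.* The $(1,1)$-part of (14) is
$$T_{\nu\gamma,\bar\mu}+\bar b_\mu T_{\nu\gamma}=\epsilon_{\gamma\alpha\mu}p_{\alpha\nu}+\delta_{\nu\mu}u_\gamma \tag{16}$$
for some $u_\gamma$. It gives $T_{13,\bar2}=-T_{12,\bar3}=p_{11}$, and by conjugation $T_{21,3}=-T_{31,2}=\bar p_{11}$. The coefficient of $\Theta_1$ in (14) with $\gamma=1$ gives $T_{21,3}=T_{31,2}$. So $p_{11}=0$.

Combining (16) for $(\nu,\gamma,\mu)=(2,2,1),(3,3,1),(2,1,2),(3,1,3)$, we eliminate $p$ and $u$:
$$U_{22,\bar1}-U_{33,\bar1}+2|b|^2+U_{21,\bar2}-U_{31,\bar3}=0 .$$
Differentiating the first two identities of (15) gives
$$U_{21,\bar2}-U_{31,\bar3}=-q_{22}-q_{33}=2\tau^2,$$
$$U_{22,\bar1}-U_{33,\bar1}=|b|^2+\bar p_{11}+q_{11}=2|b|^2-\tau^2 .$$
Hence $4|b|^2+\tau^2=0$, a contradiction. ∎

### 5.5 Solution of the structure equations

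From now on $T=0$ and $n\ge3$ is arbitrary.

**Proposition 3.** *If $b$ vanishes identically, then $\nabla\Phi=0$. If $b\ne0$, then*
$$\zeta=0,\qquad s_{\alpha\gamma}b_\gamma=0,\qquad s_{\alpha\gamma,\mu}=b_\mu s_{\alpha\gamma}+b_\alpha s_{\mu\gamma},\qquad Db_\alpha=b_\alpha(b+2\bar b)-|b|^2\bar\theta^\alpha . \tag{17}$$

**Proof.** We have $D\kappa_{\beta\alpha}=(Db_\beta-b_\beta b)\wedge\bar\theta^\alpha-(Db_\alpha-b_\alpha b)\wedge\bar\theta^\beta$. Its $(1,1)$-part has rank at most $2<n$, so (10) gives $p=0$. Contracting the $(0,2)$-part of (10), we find
$$(n-2)q+(\operatorname{tr}q)I=\langle h,\operatorname{tr}h\rangle-h^2=-s^2+i(n-2)s_\zeta-(n-1)|\zeta|^2I .$$
In particular, $2(n-1)\operatorname{tr}q=-\operatorname{tr}s^2-n(n-1)|\zeta|^2$. If $b$ vanishes identically, then $q=0$. Hence $h$, $\kappa$ and $\operatorname{tr}\phi$ vanish, and $\nabla\Phi=0$.

Let $b\ne0$. Substituting $q$ into (13), we obtain a function $\vartheta$ with
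$$s^2+2(n-2)B=\vartheta I,\qquad q=2B+is_\zeta-cI,\qquad c=\frac{|\zeta|^2}2+\frac{\vartheta+2|b|^2}{2(n-1)} . \tag{18}$$

Define $v_\alpha$ by $(n+2)v_\alpha=h^*_{\alpha\gamma}b_\gamma$, where $h^*=s-i\zeta I$. The $(1,1)$-part of (11) is
$$h_{\alpha\gamma,\mu}=b_\mu h_{\alpha\gamma}+b_\alpha h^*_{\mu\gamma}-(n+2)\delta_{\alpha\gamma}v_\mu+\delta_{\mu\gamma}u_\alpha$$
for some $u_\alpha$. The conjugate of the $(0,2)$-part says that $h^*_{\alpha\gamma,\mu}$ is symmetric in $\alpha,\mu$. Put $y_\mu=2i(b_\mu\zeta-\zeta_{,\mu})$. The symmetry gives $u=y-(n+2)v$, and the trace over $\alpha,\gamma$ gives $\frac n2y=(n+2)v+(n+1)u$. Thus $y=2nv$ and $u=(n-2)v$, that is,
$$s_{\alpha\gamma,\mu}=b_\mu s_{\alpha\gamma}+b_\alpha h^*_{\mu\gamma}-2\delta_{\alpha\gamma}v_\mu+(n-2)\delta_{\mu\gamma}v_\alpha,\qquad \zeta_{,\mu}=b_\mu\zeta+in\,v_\mu. \tag{19}$$

Differentiate the first identity of (18), using (19) and $B_{\alpha\gamma,\mu}=b_\alpha b_\mu\bar b_\gamma+b_\alpha q^*_{\mu\gamma}$. The terms cubic in $b$ cancel, leaving
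$$(\vartheta_{,\mu}-2\vartheta b_\mu)\delta_{\alpha\gamma}=2n\langle v_\alpha,s_{\mu\gamma}\rangle-4\langle v_\mu,s_{\alpha\gamma}\rangle-2i(n-2)b_\alpha(s_\zeta)_{\mu\gamma}+\delta_{\mu\gamma}W_\alpha, \tag{20}$$
where
$$W_\alpha=\big(\vartheta-2(n-2)c\big)b_\alpha-i(s_\zeta)_{\alpha\beta}b_\beta+(n-2)\langle s_{\alpha\beta},v_\beta\rangle .$$

In the normalised frame, introduce the real numbers $\ell=(s^2)_{11}$ and $t=\langle s_{11},\zeta\rangle$. Let $C$ and $W$ be $\vartheta_{,1}-2\vartheta|b|$ and $W_1$, multiplied by $(n+2)/|b|$. By (18),
$$W=\frac{n^2-2n+4}{n-1}\,\ell-(n^2-4)|\zeta|^2-2in\,t .$$
The trace of (20) over $\alpha,\gamma$, its trace over $\mu,\gamma$, and its component with all indices equal to $1$ give, respectively,
$$\begin{aligned}nC&=2n(\ell-it)-2i(n^2-4)t+W,\\ C&=-4(\ell-it)+nW,\\ C&=(2n-4)(|s_{11}|^2-it)-2i(n^2-4)t+W.\end{aligned}$$
The first two equations yield
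$$(n-1)(n^2-4)\big[(n+1)|\zeta|^2-\ell+2it\big]=0 .$$
So $t=0$ and $\ell=(n+1)|\zeta|^2$. The third equation then gives $|s_{11}|^2=|\zeta|^2$.

Thus $\bar b_\alpha(s_\zeta)_{\alpha\gamma}b_\gamma$ vanishes identically. Differentiate it along $e_1$, using (18) and (19). After division by $-i|b|$ the result is
$$\frac{n-2}{n+2}\,|b|^2|\zeta|^2+(s_\zeta^2)_{11}=0 .$$
Both terms are non-negative, so $\zeta=0$. Then $\ell=0$, which means that $s_{\alpha\gamma}b_\gamma=0$ and $v=0$. Finally $\vartheta=2(n-2)|b|^2$ and $c=|b|^2$, and (17) follows. ∎

The first alternative of Proposition 3 is case (b). It remains to integrate the second.

### 5.6 Reconstruction of the cone

Let $\mathcal W$ be the image of $\Sigma_\infty$ under $(x,\Phi,s,b)$. Near a generic point it is a manifold. By (17), the derivatives $\partial_a$ of these functions are expressed through the functions themselves. Hence the $\partial_a$ are vector fields on $\mathcal W$.

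By Proposition 2, $d^2f=(Zf)\,\omega$ for a vector field $Z$ on $\mathcal W$. Equivalently, $[\partial_a,\partial_c]=\omega(e_a,e_c)Z$ modulo the span of the $\partial_a$. Since $\zeta=0$, we have $d^2x=0$. Substituting (17), we see that the left-hand sides of (10) and (11) vanish exactly, while that of (12) equals $-2(n-1)|b|^2\theta^\alpha\wedge\bar\theta^\alpha\neq0$. Therefore:

$(\ast)$ *$Z$ preserves $x$, $V$ and the complex structure $J$ of $V$, and it changes the phase of $\Omega$.*

Exterior multiplication by $\omega$ is injective on one-forms. The Jacobi identity therefore shows that the $\partial_a$ and $Z$ span an integrable distribution. By $(\ast)$, $x$ maps each leaf onto a submanifold $Y^{2n}$ with tangent spaces $V$, and $J$ descends to $Y$. Every solution maps into a leaf, so it is a Lagrangian submanifold of such a $Y$.

The structure $J$ is integrable because $\kappa$ has type $(0,1)$. By (9), $d\omega=-2(b+\bar b)\wedge\omega$, so $b$ also descends to $Y$. The second fundamental form $s$ of $Y$ is $J$-invariant and trace-free.

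Consider the isotropic tangent vector $a=b_\alpha\bar e_\alpha$. By (17),
$$da=(b+2\bar b)\,a+b\,\bar a-|b|^2dx,\qquad d|b|=|b|(b+\bar b).$$
It follows that $\operatorname{Im}a/|b|$ is constant, and that the point $x+\operatorname{Re}a/|b|^2$ moves along a fixed line parallel to it. The vectors $\operatorname{Re}a$ and $\operatorname{Im}a$ are orthogonal and tangent to $Y$. Hence $Y$ is an open part of $\mathbb R\times\mathrm{Cone}(F)$, for a submanifold $F$ of a unit sphere. The distance to the axis is $\rho=1/(\sqrt2\,|b|)$.

Since $b+\bar b=-d\log\rho$, the metric $\rho^{-2}g_Y=g_{H^2}+g_F$ is Kähler. The plane spanned by $\operatorname{Re}a$ and $\operatorname{Im}a$ is $J$-invariant, so this is a product of Kähler manifolds. Thus $F$ is Kähler, is minimal in the unit sphere, and has $J$-invariant second fundamental form.

We now apply a theorem of Ferus [12]: *an isometrically immersed Kähler manifold in Euclidean space with $\mathrm{II}(Ju,Jv)=\mathrm{II}(u,v)$ is locally the product of an affine subspace and standardly embedded irreducible Hermitian symmetric spaces of compact type.* There is no affine factor, since $F$ lies in a sphere. By minimality, the coordinate functions of $F$ have eigenvalue $2(n-1)$. So $\mathrm{Ric}=(n-1)g_F$ on every factor, and $Y$ is congruent to an open part of $Y_F$.

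This is case (d), and the proof of Theorem 1 is complete. ∎

## 6 Existence, and first-order systems

### 6.1 Proof of Theorem 2

The second fundamental form of $Y_F$ is $J$-invariant and trace-free. Its trace on a Lagrangian plane is half of its full trace, and so is zero. Hence a Lagrangian submanifold is minimal in $Y_F$ if and only if it is minimal in Euclidean space.

To count these submanifolds we use the unit canonical bundle, as Bryant [3] did for Kähler–Einstein manifolds. The computation below shows that $H^2\times F$ is almost Einstein in the sense of Behrndt [2], and that the associated conformal metric is exactly the metric of $Y_F$.

Let $\omega_0=\omega_H+\omega_F$ be the Kähler form of $g_0=g_{H^2}+g_F$, where $\omega_H=dt\wedge d\rho/\rho^2$. Let $\hat Y$ be the unit canonical bundle of $g_0$, with tautological form $\hat\Omega$. Normalise its connection form $\eta_0$ so that $d\eta_0$ is the Ricci form $-\omega_H+(n-1)\omega_F$.

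An oriented Lagrangian submanifold $M$ has a canonical lift to $\hat Y$, on which $\hat\Omega$ is real and positive. On this lift $\eta_0=\iota_{H_0}\omega_0$, where $H_0$ is the trace of the second fundamental form of $M$ for $g_0$ [9]. Minimality for $\rho^2g_0$ means that $H_0$ is the normal component of $n\operatorname{grad}_{g_0}\log\rho=n\rho\,\partial_\rho$. Equivalently, the lift annihilates
$$\eta=\eta_0+n\,dt/\rho .$$
Now
$$d\eta=-\omega_H+(n-1)\omega_F+n\omega_H=(n-1)\omega_0 .$$
So $\eta$ is a contact form, and minimal Lagrangian submanifolds correspond to Legendrian submanifolds on which $\operatorname{Im}\hat\Omega=0$.

In Darboux coordinates this is one analytic second-order equation for one generating function. Its symbol is that of the Laplacian, since the variation of the phase of a Lagrangian plane is the trace of the corresponding symmetric matrix. The equation is therefore involutive, and its solutions depend on two functions of $n-1$ variables.

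For the last claim, choose a Lagrangian plane $P$ on which some normal component $s_0$ of the second fundamental form of $Y_F$ is nonzero. The $JP$-components of the second fundamental form of a solution tangent to $P$ can be changed by the partial derivatives of any trace-free cubic.

The trace-free quadratic forms on $P$ form an irreducible $SO(n)$-module of dimension greater than $n$. So there is a trace-free cubic whose $n$ partial derivatives, together with $s_0|_P$, are independent. A large multiple of it gives a solution whose first normal space has dimension greater than $n$. By analyticity this holds for a generic solution, which therefore lies in no affine subspace of dimension $2n$. ∎

### 6.2 Proof of the Corollary

(i) In the flat type, Lemma 6 shows that the tangent planes of solutions through a point fill an open subset of $\mathrm{Gr}(n,V)$. In the situation of Sect. 5.6, Lemma 6 and $(\ast)$ show that they fill an open subset of the full Lagrangian Grassmannian of $V$. In both cases they include an arc
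$$(\cos t\;f_1+\sin t\;w)\wedge f_2\wedge\dots\wedge f_n$$
with $f_1,\dots,f_n,w$ orthonormal.

No $n$-form is identically equal to $1$ on such an arc, so the solutions are not all calibrated by one form. If $\Sigma$ had order one, its tableau would contain $f_1\otimes w$. The prolongation would then contain $f_1^2\otimes w$, which is not trace-free, and $\Sigma$ would have non-minimal solutions.

(ii) Let $\Sigma$ be defined by an $m$-subset $X$. Then $K$, and hence $\Phi$, depends only on $P\in X$. By (i), $\Phi$ is a Harvey–Lawson calibration and is constant along solutions, on an open subset of $\Sigma_\infty$.

Thus the differential of $\Phi$ on $X$ annihilates $\mathrm{II}(u,\cdot)$ for all $u\in P$ and all $\mathrm{II}$ in an open subset of the first prolongation of $T_PX$. By involutivity these contractions span $T_PX$. So $\Phi$ is constant on an open subset of $X$, and by analyticity $X\subset X_\Phi$. By (7), $T_PX\supset T_PX_\Phi$. Hence $X$ is open in $X_\Phi$. ∎

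## 7 Concluding remarks

We have classified the systems of minimal submanifolds of Euclidean space whose solutions depend on functions of $n-1$ variables. We end with the limits of this result and some questions.

- The restriction $n\ge3$ is necessary. For $n=2$ the Gauss map is a holomorphic curve in a quadric. By the Weierstrass representation, any complex subvariety of positive dimension in that quadric gives a family depending on functions of one variable.

- Systems with $s_{n-1}=0$ are not covered. They include complex submanifolds of complex dimension at least two, and Landsberg's three-dimensional examples in $\mathbb R^5$. Their characteristic varieties are proper subvarieties of $\mathcal Q$. It would be interesting to know which subvarieties occur.

- Sects. 3 and 5 use the positivity of the metric, so the indefinite case needs a separate analysis.

- The global theory of minimal Lagrangian submanifolds of $Y_F$ remains to be developed. In particular, one may ask which of them are complete, and which are stable in Euclidean space.
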